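\documentclass[reqno, 11pt, a4paper, oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ej}[teo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{The quadratic structure of large ill-distributed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $A\subseteq[N]$ occupies at most $\alpha p$ residue classes for some $\alpha<1$ and every prime $p\le N^{\varepsilon}$, then all but $\sqrt N\exp(-(\log N)^{c})$ of its elements are values of at most $\log_2\frac1{1-\alpha}$ rational quadratics. This solves the inverse problem for the large sieve at the square-root threshold and proves a conjecture of Green and Harper. It also breaks the square-root barrier for sumsets contained in the primes.
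\end{abstract}

\maketitle

\section{Introduction}

By the large sieve, a set $A\subseteq[N]=\{1,\dots,N\}$ occupying at most $(p+1)/2$ residue classes modulo every odd prime has $O(\sqrt N)$ elements. The squares attain this bound. The inverse problem for the large sieve, raised by Helfgott and Venkatesh \cite{HV} and by Croot and Lev \cite{CL}, asks whether every set that comes close to it must be explained by a quadratic polynomial (see also \cite{GH} and \cite[Problem 47]{G}). Algebraic structure is known for subsets of $[N]^d$ occupying $\ll p^{\kappa}$ classes with $\kappa<d$ \cite{HV,W1,W2}, but when $d=1$ such sets have polylogarithmic size. Our concern is with sets that are only required to miss a fixed proportion of the classes. We write $A_p$ for the reduction of $A$ mod $p$.

\begin{defi}[Ill-distributed sets]
Let $0<\alpha<1$ and $\varepsilon>0$. A set $A\subseteq[N]$ is \emph{$(\alpha,\varepsilon)$-ill-distributed} if
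$$\sum_{p\le N^{\varepsilon},\ |A_p|>\alpha p}\frac{\log p}{p}\le(\log N)^{1/200}.$$
\end{defi}

Green and Harper \cite{GH} improved the large sieve bound when the sets $A_p$ have additive structure, and proved stability results for sets already known to have a large intersection with a quadratic. The difficulty has been to produce that intersection. For $|A|\gg\sqrt N$ and $|A_p|\le p/2+O(1)$, Hanson \cite{Ha} found a quadratic containing $\gg\log N$ elements of $A$, and Croot, Mao, Pohoata and Yip \cite{CMPY} recently raised this to $\exp(c\sqrt{\log N/\log\log N})$. We show that one quadratic contains essentially the whole set. Below, the \emph{height} of a polynomial in $\Q[y]$ is the largest absolute value of a numerator or denominator of its coefficients.

\begin{teo}\label{half}
Let $\eta>0$ and let $N$ be large in terms of $\eta$. Suppose that $A\subseteq[N]$ occupies at most $(p+1)/2$ classes for every odd prime $p\le\sqrt N$, and that
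$$|A|\ge\sqrt N\exp\left(-(\log N)^{1/200}\right).$$
Then there is a quadratic $\psi\in\Q[y]$ of height at most $N^2$ with $|A\setminus\psi(\Z)|\le N^{\eta}$.
\end{teo}

This contains Conjecture 1.1 of \cite{CMPY}, which asks for a positive proportion of $A$ when $|A|\gg\sqrt N$. For infinite sets we obtain Conjecture 1.7 of \cite{GH}.

\begin{coro}\label{infinite}
Let $\mathcal A$ be a set of positive integers with $|\mathcal A_p|\le(p+1)/2$ for all large primes $p$. Then either all but finitely many elements of $\mathcal A$ lie in $\psi(\Q)$ for some quadratic $\psi\in\Q[y]$, or for every $k$ there are arbitrarily large $N$ with $|\mathcal A\cap[N]|<\sqrt N/(\log N)^k$.
\end{coro}

The method requires neither the proportion $1/2$ nor any information at large primes, and it gives the following general statement.

\begin{teo}\label{main}
Let $0<\alpha<1$, $\varepsilon>0$, and let $N$ be large in terms of $\alpha$ and $\varepsilon$. For every $(\alpha,\varepsilon)$-ill-distributed set $A\subseteq[N]$ there are quadratics $\psi_1,\dots,\psi_r\in\Q[y]$ of height at most $N^2$, with $0\le r\le\log_2\frac1{1-\alpha}$, such that
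$$\left|A\setminus\left(\psi_1(\Z)\cup\dots\cup\psi_r(\Z)\right)\right|<\sqrt N\exp\left(-(\log N)^{1/200}\right).$$
\end{teo}

The bound on $r$ is optimal whenever $\log_2\frac1{1-\alpha}$ is not an integer (Example \ref{union}). We do not expect the size of the exceptional set to be optimal. In particular, we do not obtain the power saving predicted by \cite[Conjecture 1.5]{GH}, nor do we reach the sets of size $N^{\eta}$ considered in \cite{HV}.

Our last result is an application to the primes. If $A,B\subseteq[N]$ and $A+B$ consists of primes, the large sieve gives $|A||B|\ll N$ (see \cite{PSS}), and so $\min(|A|,|B|)\ll\sqrt N$.

\begin{coro}\label{primes}
If $N$ is large, $A,B\subseteq[N]$ and every element of $A+B$ is prime, then $\min(|A|,|B|)\le\sqrt N\exp(-(\log N)^{1/250})$.
\end{coro}

Ostmann conjectured that no sumset $\mathcal A+\mathcal B$ with $|\mathcal A|,|\mathcal B|\ge2$ differs from the primes by a finite set. Elsholtz \cite{El} showed that both summands would have $\gg\sqrt N/(\log N)^5$ elements up to $N$, so Corollary \ref{primes} implies this conjecture. A proof of it was recently given by OpenAI \cite{OAI}. That proof uses that the sumset covers all large primes, and it does not yield an inverse theorem.

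Our argument owes a great deal to \cite{OAI}, although we quote no result from it. We work with functions mod $p$ that have mean zero but are positive on $A$. Poisson summation converts their bias into a lower bound for a sum over rational numbers. Repeated use of the Cauchy--Schwarz inequality then doubles the number of prime factors in the denominators, until the lower bound contradicts the symmetry of the sum in these primes. This scheme, with the roles of its variables and its expansion over trees, comes from \cite{OAI}, and Lemma \ref{centre} closely follows Section 3 of that paper.

Two further ingredients are needed. First, the scheme requires functions with bounded Fourier transform, and this is where \cite{OAI} uses coverage of the primes. We show that every large ill-distributed set has such functions, by combining the differenced larger sieve of \cite{GH} with an equidistribution argument in the style of Hooley \cite{Ho}. Second, we freeze a new group of primes at every doubling, a device related to the anchor variables of \cite{OAI}. Orthogonality can then be detected at a single vertex of the tree, where the only obstruction is the Legendre symbol. This removes the need to study characters of higher order or to compare entire trees, and it lets the depth grow with $N$.

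Section \ref{examples} contains some examples. In Section \ref{deduction} we reduce all our results to Proposition \ref{key}, which finds one quadratic containing $N^{1/2-o(1)}$ elements of $A$. Section \ref{tests} constructs the functions mentioned above, and Section \ref{transfer} proves that proposition.

\section{Some examples of large ill-distributed sets}\label{examples}

In these examples all quadratics have height at most $N^2$.

\begin{ej}[Unions of quadratics]\label{union}
By Weil's bound, the values of $y^2+1,\dots,y^2+r$ occupy $(1-2^{-r})p+O_r(\sqrt p)$ classes mod $p$, so they form an ill-distributed set for every $\alpha>1-2^{-r}$. The large sieve, applied to $y$, shows that a quadratic whose rational image differs from that of $y^2+j$ contains at most $N^{1/4+o(1)}$ of its values in $[N]$. Hence $r$ quadratics are needed in Theorem \ref{main}.
\end{ej}

\begin{ej}[Cubics]
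The values of $y^3+y$ occupy $2p/3+O(1)$ classes mod $p$. There are $\gg N^{1/3}$ of them in $[N]$, and the same argument shows that at most $N^{1/6+o(1)}$ lie on any quadratic. Thus, for $\alpha>2/3$, the exceptional set in Theorem \ref{main} can have $\gg N^{1/3}$ elements.
\end{ej}

\begin{ej}[Stray elements]
Let $A$ consist of $1$ and of the numbers $y^2+2\le N$ for which $y$ has no prime factor $p\equiv3\pmod4$. Then $|A|\gg\sqrt{N/\log N}$. If $p\equiv1\pmod 4$, the element $1$ is a value of $y^2+2$ mod $p$. If $p\equiv3\pmod 4$, the class $2$ is omitted. So $|A_p|\le(p+1)/2$ for all odd $p$, and Theorem \ref{half} cannot assert that $A\subseteq\psi(\Z)$.
\end{ej}

\section{The proof of Theorem \ref{main}}\label{deduction}

\subsection{Notation}
We fix $\alpha$ and $\varepsilon$, assuming as we may that $\varepsilon\le1/5$, and take $N$ large. Implied constants and $o(1)$ terms may depend on $\alpha$ and $\varepsilon$. We put
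$$L=\log N,\quad K=L^{1/200},\quad\Lambda=\exp(L^{0.96}),\quad\delta=\exp(-L^{0.1}),\quad\beta=1-\alpha.$$
We write $\Z_q=\Z/q\Z$ and $e(x)=e^{2\pi ix}$. We use $\chi_M$ for the Jacobi symbol modulo an odd $M$, $\omega(n)$ for the number of prime factors of $n$, and $\E$ for an average, which is uniform unless another law has been specified. The \emph{weight} of a set of primes is the sum of $(\log p)/p$ over it. A set of $N^{o(1)}$ primes has weight $o(L)$.

We use two forms of the large sieve \cite[Chapter 7]{IK}. If $\xi$ runs over distinct fractions mod $1$ with denominators at most $Q$, and if $X\subseteq[0,M]$ is a set of integers missing $\lambda(p)$ classes mod $p$, then
\begin{equation}\label{large}
\sum_{|n|\le N}\Big|\sum_\xi a_\xi e(n\xi)\Big|^2\ll(N+Q^2)\sum_\xi|a_\xi|^2,\qquad\sum_{p\le Q}\frac{\lambda(p)}p\ll\frac{M+Q^2}{|X|}.
\end{equation}
For a set of integers $X\subseteq[-N,N]$, let $c_p(X)\ge1/|X_p|$ be the probability that two independent elements of $X$ are congruent mod $p$. Counting prime factors of differences gives Gallagher's inequality \cite{Ga}
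\begin{equation}\label{larger}
\sum_{p\le Q}c_p(X)\log p\le\log 2N+O(Q/|X|).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Consider a quadratic $\psi(y)=(uy^2+n)/w$, where $u,n,w$ are integers, $u$ is squarefree, $1\le|u|,w\le\Lambda$ and $|n|\le\Lambda N$. We call $\psi$ \emph{rich} for $A$ if $\psi(y)\in A$ for at least $\sqrt N/\Lambda$ integers $y\ge0$. Since $u$ is squarefree, $\psi(\Q)\cap\Z\subseteq\psi(\Z)$. The heart of the paper is the following proposition.

\begin{prop}\label{key}
Every $(\alpha,\varepsilon)$-ill-distributed set $A\subseteq[N]$ with $|A|\ge\sqrt Ne^{-K}$ has a rich quadratic.
\end{prop}

Suppose $\psi$ is rich, and let $\lambda(p)$ count the classes mod $p$ missed by $\{y\ge0:\psi(y)\in A\}$. By \eqref{large},
\begin{equation}\label{missed}
\sum_{p\le Q}\frac{\lambda(p)}{p}\le N^{o(1)}\left(1+\frac{Q^2}{\sqrt N}\right).
\end{equation}
In particular,
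\begin{equation}\label{fill}
|\psi(\Z_p)\setminus A_p|\le p/L\quad\text{for all but $N^{o(1)}$ primes }p\le N^{1/5}.
\end{equation}
To compare different quadratics we need a supply of non-residues, which a classical argument provides.

\begin{lema}\label{nonres}
Let $\eta>0$, $y\ge2$, and let $\Delta$ be an integer that is not a square. The odd primes $p\le y$ with $\chi_p(\Delta)=-1$ have weight at least $\frac12\log y-(\frac18+\eta)\log|\Delta|-O_\eta(1)$.
\end{lema}

\begin{proof}
Let $\chi$ be the primitive character of $\Q(\sqrt\Delta)$, of conductor $q\le4|\Delta|$, and put $r=1*\chi\ge0$. Burgess's bound \cite[Chapter 12]{IK} gives $\sum_{n\le x}\chi(n)\ll_\eta x^{1-c}$ for $x\ge q^{1/4+\eta/2}$, with $c=c(\eta)>0$. By the hyperbola method and Siegel's bound $L(1,\chi)\gg q^{-o(1)}$, after decreasing $c$ we have
$$R(x):=\sum_{n\le x}r(n)=xL(1,\chi)\left(1+O_\eta(x^{-c})\right)\qquad\text{for }x\ge x_0:=q^{1/4+\eta}.$$
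Logarithmic differentiation of $\zeta(s)L(s,\chi)$ shows that
$$R(x)\log x\ge\sum_{p\le y}(1+\chi(p))R(x/p)\log p.$$
Taking $x=yx_0$ gives $\sum_{p\le y}\chi(p)(\log p)/p\le\log x_0+O_\eta(1)$. The lemma follows from Mertens's estimate, as the primes dividing $2\Delta$ have weight $O(\log\log3|\Delta|)$.
\end{proof}

\begin{lema}\label{few}
Let $r$ be a fixed integer with $1-2^{-r}>\alpha$. An $(\alpha,\varepsilon)$-ill-distributed set cannot have rich quadratics $\psi_1,\dots,\psi_r$ with distinct images $\psi_i(\Q)$. This remains true if $\Lambda$ is replaced by $2\Lambda$.
\end{lema}

\begin{proof}
Write $\psi_i=(u_iy^2+n_i)/w_i$. Suppose first that the centres $n_i/w_i$ are distinct. They are then distinct modulo all but $O(L)$ primes, and Weil's bound shows that, apart from $O(L)$ primes, $\bigcup_i\psi_i(\Z_p)$ has $(1-2^{-r})p+O_r(\sqrt p)$ elements. Suppose instead that $\psi_i$ and $\psi_j$ have the same centre. Then $\Delta=u_iw_iu_jw_j$ is not a square, and $\psi_i(\Z_p)\cup\psi_j(\Z_p)=\Z_p$ whenever $\chi_p(\Delta)=-1$. In both cases \eqref{fill}, together with Lemma \ref{nonres} in the second, gives $|A_p|>\alpha p$ on a set of primes $p\le N^\varepsilon$ of weight $\gg L$.
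\end{proof}

To prove Theorem \ref{main}, apply Proposition \ref{key}, remove $\psi(\Q)$ from $A$, and repeat as long as $\sqrt Ne^{-K}$ elements remain. The quadratics obtained are rich for $A$ and have distinct images. By Lemma \ref{few}, there are at most $\log_2\frac1{1-\alpha}$ of them. \qed

\subsection{The remaining statements}

\begin{proof}[Proof of Theorem \ref{half}]
Let $\psi$ be given by Proposition \ref{key} with $\alpha=0.7$, and put $E=A\setminus\psi(\Z)$. It suffices to rule out $|E|\ge N^{4\eta}$ for fixed $\eta<1/24$. Let $\cP$ be the set of primes in $(N^{\eta/20},N^{1/4+\eta}]$ with $\lambda(p)\le\min(\sqrt p,N^{3\eta})$. By \eqref{missed} with $Q=N^{1/4}$ and $Q=N^{1/4+\eta}$, the other primes of this interval have weight $o(1)$.

For $a\in E$ the integer $u(wa-n)$ is a non-square of size at most $N^{1+o(1)}$. By Lemma \ref{nonres}, the primes $p\in\cP$ with $a\notin\psi(\Z_p)$ have weight at least $\eta L/3$. So, on a subset of $\cP$ of weight at least $\eta L/6$, a proportion at least $\eta/2$ of $E$ lies outside $\psi(\Z_p)$. Now $A_p$ contains all but at most $\lambda(p)$ of the $(p+1)/2$ elements of $\psi(\Z_p)$, so it has at most $\lambda(p)$ other elements. For these primes, therefore, $c_p(E)\ge\eta^2/(4\lambda(p))\ge2/|E|$. Two random elements of $E$ are then distinct and congruent mod $p$ with probability $\gg\eta^2/\sqrt p$. Multiplying by $\log p$ and summing gives $L\gg\eta^3N^{\eta/40}L$, a contradiction.
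\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
By \cite[Theorem 1.6]{GH}, if both alternatives fail then $|\mathcal A\cap[N]\cap\psi(\Q)|\le N^{1/4+o_\psi(1)}$ for every fixed rational quadratic $\psi$. However, failure of the second alternative gives a rich quadratic $\psi_j$ for $\mathcal A\cap[2^j]$ for every large $j$. Lemma \ref{few}, with $\alpha=0.7$ and $r=2$, shows that $\psi_j(\Q)=\psi_{j+1}(\Q)$. So a fixed quadratic contains $N^{1/2-o(1)}$ elements of $\mathcal A\cap[N]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
We follow the route of \cite{El} and \cite[Theorem 1.8]{GH}. Suppose the bound fails, put $Q=\sqrt N\exp(-2L^{1/250})$, and delete from $A$ its elements up to $Q$. Then $A_p$ and $-B_p$ are disjoint for $p\le Q$, and \eqref{larger} gives
$$\sum_{p\le Q}\frac{\log p}p\left(\frac p{|A_p|}+\frac p{|B_p|}-4\right)\ll L^{1/250}.$$
The bracket is non-negative, and it is at least $1/2$ if $|A_p|$ or $|B_p|$ exceeds $2p/3$. So both sets are $(2/3,1/5)$-ill-distributed, and they have rich quadratics $\psi=(uy^2+n)/w$ and $\psi'=(u'y^2+n')/w'$.

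By \eqref{fill}, $\psi(\Z_p)$ and $-\psi'(\Z_p)$ share $o(p)$ elements for all but $N^{o(1)}$ primes $p\le N^{1/5}$. This forces $n/w=-n'/w'$, and then it forces $\chi_p(\Delta)=-1$, with $\Delta=-uwu'w'$, for all but $N^{o(1)}$ of these primes. Put $X=N^{1/11}$. Every prime factor of $\Pi=\prod_{x\le X}|4\Delta x^2-1|$ satisfies $p\le N^{1/5}$ and $\chi_p(\Delta)=1$, so there are only $N^{o(1)}$ of them. Each contributes $O(X(\log p)/p+L)$ to $\log\Pi$. Thus $\log\Pi=o(XL)$, whereas plainly $\log\Pi\gg XL$.
\end{proof}

\section{Test functions}\label{tests}

It remains to prove Proposition \ref{key}. Passing to a subset, we assume from now on that $A$ is $(\alpha,\varepsilon)$-ill-distributed, that $|A|=\lceil\sqrt Ne^{-K}\rceil$, and that $A$ has no rich quadratic.

\subsection{Poisson summation}
A prime $p\le N^\varepsilon$ is \emph{good} if $|A_p|\le\alpha p$. If $Y$ is a power of $2$ and $(Y,2Y]$ contains at least $Y/(2\log Y)$ good primes, we call the set of these good primes a \emph{block of scale $Y$}. In a large dyadic interval below $N^\varepsilon$ that gives no block, the primes that are not good have weight $\gg1$. Hence, whenever $e^K\le Y\le N^{0.9\varepsilon}$, there are at least $K$ blocks with scales in $[Y,Ye^{O(K)}]$.

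A \emph{test function} mod $p$ is a function $f_p:\Z_p\to\mathbb R$ with $\E f_p=0$ and $\E f_p^2\le1$. The \emph{standard} one is ${\bf 1}_{A_p}-|A_p|/p$. It is non-negative on $A$, and at least $\beta$ there if $p$ is good. The \emph{transform} of $f_p$ is
$$g_p(b)=p^{-1/2}\sum_{x\in\Z_p}f_p(x)e(-bx/p).$$
It satisfies $g_p(0)=0$, $g_p(-b)=\overline{g_p(b)}$ and $\E|g_p|^2\le1$. For $x\in\Q$ we put $\gamma_p(x)=g_p(px\bmod p)$ if $x$ has $p$-adic valuation $-1$, and $\gamma_p(x)=0$ otherwise. Adding a $p$-integral rational to $x$ does not change $\gamma_p(x)$. We write $f_M$ and $\gamma_M$ for the products of $f_p$ and $\gamma_p$ over the prime factors of $M$, with multiplicity.

Fix an even Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[0,1]$, such that $\widehat\varphi$ is non-negative and supported in $(-1,1)$. For squarefree $M$, Poisson summation gives
\begin{equation}\label{poisson}
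\sum_n\varphi(n/N)f_M(n)=\frac N{\sqrt M}\sum_{s\in\Z}\gamma_M(s/M)\widehat\varphi(sN/M).
\end{equation}
It also gives $\sum_n\varphi(n/N)F(n)=N\widehat\varphi(0)\E F$ whenever $F$ has period at most $N$.

\begin{lema}\label{positive}
Let $q$ be a random squarefree integer with $1<q\le Q\le N$, all of whose prime factors exceed $Q^2/N$. Let $q'$ be an independent copy and $M=qq'$. Then
$$\sum_{a\in A}\left(\E f_q(a)\right)^2\le O\Big(N\max_v\mathbb P(q=v)\Big)+\E\,\frac N{\sqrt M}\sum_{s\ne0}\gamma_M(s/M)\widehat\varphi(sN/M).$$
\end{lema}

\begin{proof}
Bound the left side by $\E\sum_n\varphi(n/N)f_q(n)f_{q'}(n)$ and apply \eqref{poisson} to the coprime pairs. For the other pairs, $f_qf_{q'}$ has period at most $N$, and its mean is $0$ unless $q=q'$, when it is at most $1$. These pairs contribute nothing to the sum over $s$, since a prime whose square divides $M$ is too large to divide $s$.
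\end{proof}

\subsection{Removing the Legendre symbol}
In this subsection $k=\lfloor L^{1/4}/2\rfloor$. Define $Z$ by $Z^{2k}=NZ^{3/2}$, so that $\log Z\sim L^{3/4}$.

\begin{prop}\label{uniform}
Let $\cL$ consist of at least half of the primes of a block of scale $Ze^{O(K)}$. There are test functions $f_\ell$, $\ell\in\cL$, such that
\begin{equation}\label{unif}
\left|\E_bg_\ell(b)e(tb/\ell)\right|\le2\delta,\qquad\left|\E_b\chi_\ell(b)g_\ell(b)e(tb/\ell)\right|\le2\delta\qquad(t\in\Z_\ell),
\end{equation}
and $\E_{\ell\in\cL}f_\ell(a)\ge\beta/2$ for all but at most $|A|/L$ elements $a\in A$.
\end{prop}

The main point is that correlation with translated Legendre symbols would produce a rich quadratic.

\begin{lema}\label{centre}
If $A'\subseteq A$ and $|A'|\ge|A|/L$, then $\E_{\ell\in\cL}\max_t|\E_{a\in A'}\chi_\ell(a-t)|\le\delta^2$.
\end{lema}

\begin{proof}
Suppose not, and put $\kappa=\delta^2/2$. There is a set $\cP\subseteq\cL$ with $|\cP|\ge\kappa|\cL|$, and for each $p\in\cP$ a function $F_p(n)=\pm\chi_p(n-t_p)$ with mean at least $\kappa$ on $A'$. Both $|\cP|^{2k}$ and every product of $2k$ primes of $\cP$ equal $NZ^{3/2}\exp(O(L^{0.35}))$.

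\emph{Step 1: amplification.} Let $D$ be a product of $h=\lceil L^{0.7}\rceil$ distinct primes from a block of scale between $e^K$ and $e^{O(K)}$. Then $\log D\ll L^{0.705}$, so $D=Z^{o(1)}$. Put $W=(1+\beta^2)^h$. With standard test functions, $\Omega=\prod_{p|D}(1+\beta f_p)$ is non-negative, has mean $1$, and is at least $W$ on $A$. For independent uniform $p_1,\dots,p_{2k}\in\cP$ let
$$I=\sum_n\varphi(n/N)\Omega(n)F_{p_1}(n)\cdots F_{p_{2k}}(n).$$
By positivity and Jensen's inequality, $\E I\ge|A'|W\kappa^{2k}=\sqrt NW^{1-o(1)}$.

Tuples with repetitions contribute $o(\sqrt N)$. Indeed, with at most $2k-2$ distinct primes the period is below $N$. Then $I\ll N$, and $I=0$ unless every prime is repeated, an event of probability at most $k^{2k}|\cP|^{-k}=N^{-1/2}Z^{-3/4+o(1)}$. With exactly $2k-1$ distinct primes, the period is $NZ^{1/2+o(1)}$ and the Fourier coefficients are at most $N^{-1/2}Z^{1/4+o(1)}$. Then $|I|\le\sqrt NZ^{3/4+o(1)}$, and this case has probability at most $Z^{-1+o(1)}$.

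Now let the primes be distinct, with product $M$, and put $S=M/N$, so that $Z^{3/2}/D\le S\le Z^{3/2}D$. Choose $t\equiv0\pmod D$ with $t\equiv t_p\pmod p$ for all $p|M$, and put $\xi=t/(MD)$. Expand $\Omega$, apply \eqref{poisson} modulo $Md$ for each $d|D$, and evaluate the Gauss sums. This gives $|I|=\sqrt N|\sum_s\chi_M(s)c(s)|$, where
$$c(s)=\sum_{d|D}\frac{\beta^{\omega(d)}\chi_M(d)}{\sqrt{dS}}\,\gamma_d\Big(\frac s{Md}\Big)\,e\Big(-\frac{sD\xi}d\Big)\,\widehat\varphi\Big(\frac s{dS}\Big).$$
Note that $c(-s)=\overline{c(s)}$. For $0<s\le DS$ write $s=uv^2$ with $u$ squarefree. As $v$ is smaller than the primes of $\cP$, we have $\chi_M(s)=\chi_M(u)$. Let $\Sigma'$ and $\Sigma''$ be the parts of $\sum_{s>0}\chi_M(s)c(s)$ with $v\le V:=Z^{3/4}/D^2$ and $v>V$ respectively. Setting both to zero for tuples with repetitions, we have shown that
\begin{equation}\label{amplified}
\E|\Sigma'|+\E|\Sigma''|\ge W^{1-o(1)}.
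\end{equation}

\emph{Step 2: the sum $\Sigma'$.} We first claim that
\begin{equation}\label{l2}
\sum_n|c(an)|^2\ll W/a\qquad\text{for integers }1\le a\le S/D.
\end{equation}
Expand the square as a sum over $d,d'$, which may be taken coprime to $a$. The product of the two $\gamma$ factors has period $D$ in $n$. Since $|f_p|\le1$, its Fourier coefficients are at most $\prod p^{-1/2}$, over the primes dividing exactly one of $d,d'$. The product of the two $\widehat\varphi$ factors is a smooth bump of length $T=\min(d,d')S/a\ge D$. Its exponential sums at any $D$ frequencies spaced by $1/D$ therefore have total size $O(T)$. So the left side of \eqref{l2} is $\ll a^{-1}\prod_{p|D}(1+\beta^2+2\beta p^{-1/2})\ll W/a$.

Let $r=\lceil L^{0.1}\rceil$ and $v\le V$. A squarefree $u$ has a divisor $u_1\le\sqrt u$ with $\omega(u)\le2\omega(u_1)+1$, and $uv^2\le DS$ implies $u_1v^2\le S/D$. Summing over squarefree $u$ and $u_1$, we deduce from \eqref{l2} that
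\begin{equation}\label{weighted}
\sum_u(2r)^{\omega(u)}|c(uv^2)|^2\ll\frac{rW}{v^2}\sum_{u_1\le N}\frac{(2r)^{2\omega(u_1)}}{u_1}\le\frac{W}{v^2}L^{O(r^2)}.
\end{equation}

The function $c$ depends on the tuple only through $\xi\bmod1$, $S$ and $M\bmod4D$. Rounding $\xi$ and $S$ to multiples of $Z^{-10}$ changes $\Sigma'$ by $O(1)$ and leaves $Z^{O(1)}$ possible functions $c$. Fix one of them, and average $|\sum_u\chi_M(u)c(uv^2)|^{2r}$ over all odd $M\le M_1$, where $M_1\ge N$ is the largest product of a tuple. If $u_1\cdots u_{2r}$ is not a square, then $\chi_M(u_1\cdots u_{2r})$ is a non-principal character in $M$ of modulus $Z^{O(r)}$. These terms contribute at most $Z^{O(r)}/N=N^{-1+o(1)}$. For the others we use Bonami's inequality \cite{Bo}, which says that for $a_u\ge0$ indexed by squarefree integers,
$$\sum_{u_1\cdots u_{2r}\text{ square}}a_{u_1}\cdots a_{u_{2r}}\le\Big(\sum_u(2r)^{\omega(u)}a_u^2\Big)^r.$$
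By \eqref{weighted} and Minkowski's inequality in $v$, the $L^{2r}$ norm of $\Sigma'$ for this fixed $c$ is at most $W^{1/2}L^{O(r^2)}$. Our random product takes each value with probability at most $Z/M_1$. Summing the moments over all the functions $c$, we get
$$\E|\Sigma'|\le Z^{O(1/r)}L^{O(r^2)}W^{1/2}=W^{1/2+o(1)}.$$

\emph{Step 3: a common centre.} By \eqref{amplified} we now have $\E|\Sigma''|\ge2$. In $\Sigma''$ we have $u\le D^6$, so $|\Sigma''|\le D^{O(1)}$ trivially. Thus $|\Sigma''|\ge1$ with probability at least $D^{-O(1)}$. For such a tuple, fix $u$, $d$ and $v\bmod D$ by the pigeonhole principle, and remove $\widehat\varphi$ by partial summation. We obtain an exponential sum of length $O(\sqrt S)$ and size at least $D^{-O(1)}\sqrt S$, whose phase is quadratic with leading coefficient $-uD^3\xi/d$.

Weyl's inequality \cite[Lemma 4.4]{GT} says that if a quadratic phase with leading coefficient $\theta$ has mean at least $\tau\in(0,1/2)$ in modulus on an interval of length $T$, then $\|j\theta\|\ll\tau^{-O(1)}T^{-2}$ for some $1\le j\ll\tau^{-O(1)}$. Hence $\|w\xi\|\le D^{O(1)}/S$ for some $1\le w\le D^{O(1)}$. It follows that $wt\equiv n\pmod M$ for some $|n|\le D^{C}N$, with $C$ a constant.

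Fix a value of $w$ that occurs with probability at least $D^{-O(1)}$, and let $\rho(n)$ count the $p\in\cP$ with $n\equiv wt_p\pmod p$. Writing $(x)_j=x(x-1)\cdots(x-j+1)$ and summing over $|n|\le D^CN$, we have
$$\sum_n(\rho(n))_{2k}\ge D^{-O(1)}|\cP|^{2k},\qquad\sum_n(\rho(n))_{2k-1}\le|\cP|^{2k-1}.$$
The second bound holds because any $2k-1$ distinct primes of $\cP$ have product $NZ^{1/2+o(1)}$, and so determine $n$. We conclude that there are an integer $n$ and a set $\cP'\subseteq\cP$ with $|\cP'|\ge D^{-O(1)}Z$ on which $F_p(a)=\sigma_p\chi_p(wa-n)$, for some signs $\sigma_p$.

\emph{Step 4: a common squarefree part.} At least $\kappa|A'|/2$ elements $a\in A'$ satisfy $\E_{p\in\cP'}F_p(a)\ge\kappa/2$. For these write $wa-n=uy^2$ with $u$ squarefree and $y>0$, and let $U\subseteq[-N^2,N^2]$ be the set of values of $u$. Since $y$ has $O(L)$ prime factors, $\E_{p\in\cP'}\sigma_p\chi_p(u)\ge\kappa/3$ for $u\in U$.

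The $12k$-th power of this average is $\sum_Ma_M\chi_M(u)$, where $M$ is odd, $M\le M_2:=(\max\cP)^{12k}$ and $\sum a_M^2\le(12k)!\,|\cP'|^{-12k}$. Note that $M_2\ge N^6$, and that the sum of $\chi_M(uu')$ over odd $M\le M_2$ is $O(N^4)$ for distinct $u,u'\in U$. Summing over $U$ and using Cauchy--Schwarz,
$$|U|^2(\kappa/3)^{24k}\ll(12k)!\,|\cP'|^{-12k}\,|U|M_2.$$
So $|U|\le D^{O(k)}\le\exp(O(L^{0.955}))$, and one value of $u$ occurs for at least $\sqrt N\exp(-O(L^{0.955}))$ values of $y$. As $|u|y^2\le D^{O(1)}N$, we get $|u|\le\Lambda$. Thus $(uy^2+n)/w$ is rich, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
We use the identity $\sum_x\chi_\ell(x-t)\chi_\ell(x-t')=\ell{\bf 1}_{t=t'}-1$. It shows that the standard test function $f^0$ mod $\ell$ equals $\sum_tc_t\chi_\ell(x-t)$, where $c_t=\E_xf^0(x)\chi_\ell(x-t)$ and $\sum c_t^2\le1$. Let $f_\ell$ be the part of this sum with $|c_t|\le\delta$. By the same identity, $f_\ell$ is a test function and $|\E_xf_\ell(x)\chi_\ell(x-t)|\le\delta+\ell^{-1/2}$ for all $t$. This is the second bound in \eqref{unif}, after evaluating a Gauss sum.

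The omitted coefficients have total size at most $1/\delta$. Hence $|f_\ell|\le1+1/\delta$, which gives the first bound. By Lemma \ref{centre}, the average over $\ell$ of the omitted parts has mean at most $\delta$ on every $A'\subseteq A$ with $|A'|\ge|A|/L$. So it cannot exceed $\beta/2$ on such a set.
\end{proof}

\subsection{Bounded transforms}

\begin{prop}\label{flat}
There is a constant $k=k(\alpha,\varepsilon)$ with the following property. If $\sqrt N/\Lambda\le Y^k\le\sqrt Ne^{-K^2}$, then there are distinct blocks $\cG_1,\dots,\cG_k$ of scales $Ye^{O(K)}$, and test functions at their primes with $|g_p|\le e^{O(K)}$, such that $\E_{p\in\cG_i}f_p(a)\ge\beta/4$ for every $i$ and all but $o(|A|)$ elements $a\in A$.
\end{prop}

We start with a bound for the number $E(A)$ of solutions in $A$ of $a_1-a_2=a_3-a_4$. It is a variant of the differenced larger sieve of \cite{GH}.

\begin{lema}\label{energy}
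There is a constant $0<\eta<1/4$ such that $E(A)\le N^{3/2-3\eta}$.
\end{lema}

\begin{proof}
Otherwise there is a sequence of examples with $E(A)\ge N^{3/2-o(1)}$. The Balog--Szemer\'edi--Gowers theorem \cite[Chapter 2]{TV} gives $A^*\subseteq A$ such that $A^*$ and $A^*-A^*$ both have $N^{1/2+o(1)}$ elements. Give the primes $p\le N^\varepsilon$ probabilities proportional to $(\log p)/p$, and put $\sigma(B)=\E_p|B_p|/p$. We show that every $B\subseteq A^*$ of size $N^{1/2-o(1)}$ has a subset $B'$ of size $N^{1/2-o(1)}$ with $\sigma(B')\le\sigma(B)-c$, for a constant $c>0$. A bounded number of iterations then gives a contradiction.

Let $H$ be the set of $h$ with $|B\cap(B-h)|\ge|B|^2/(2|A^*-A^*|)$, so that $|H|\ge|B|/2$. Put $t=\lceil40/\varepsilon\rceil$. By \eqref{larger} and Markov's inequality, with probability at least $1/2$ the prime $p$ is good, exceeds $2t$, and satisfies $c_p(B),c_p(H)\le10/(\varepsilon p)$. For such $p$, the function $\rho(h)=|B_p\setminus(B_p-h)|/p$ on $\Z_p$ is subadditive and has mean at least $\varepsilon\beta/10$.

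The set where $\rho\le\varepsilon\beta/(30t)$ has fewer than $p/t$ elements. Otherwise its $2t$-fold sumset would be $\Z_p$ by the Cauchy--Davenport theorem, giving $\rho\le\varepsilon\beta/15$ everywhere. By Cauchy--Schwarz, the proportion of $H$ reducing into this set is at most $(10/(\varepsilon t))^{1/2}\le1/2$. Averaging over $p$ and $h\in H$, we find $h$ such that $B'=B\cap(B-h)$ works with $c=\varepsilon\beta/(120t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Take $k$ even with $k\ge1/\varepsilon$ and $\eta(k/2-3)\ge6$, and choose any $k$ distinct blocks of scales $Ye^{O(K)}$. Let $R=e^{CK}$ with $C$ a large constant. Split the standard test function as $f_p^\flat+f_p^\natural+f_p^\sharp$, by restricting its transform to the frequencies where its modulus lies in
$$[0,R],\qquad(R,\sqrt p\,Y^{-\eta/2}],\qquad(\sqrt p\,Y^{-\eta/2},\infty)$$
respectively. Each part is a test function. Let $\theta_i^\natural$ and $\theta_i^\sharp$ be the averages of the last two over $p\in\cG_i$. We show that $\theta_i^\sharp\le\beta/2$ and $|\theta_i^\natural|\le\beta/4$ on all but $o(|A|)$ elements of $A$. The functions $f_p^\flat$ then have the required properties.

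\emph{Large coefficients.} Suppose $\theta_i^\sharp>\beta/2$ on a set $A'\subseteq A$ with $|A'|\ge|A|/L$. The Fourier coefficients of $f_p^\sharp$ have total size at most $Y^{\eta/2}$. So there are $b_p\not\equiv0\pmod p$ with $\E_{p\in\cG_i}|\E_{a\in A'}e(ab_p/p)|\ge Y^{-\eta}$. Put $\theta(n)=\E_{p\in\cG_i}e(nb_p/p)$. By H\"older's inequality, $\E_{a,a'\in A'}|\theta(a-a')|^k\ge Y^{-2\eta k}\ge N^{-\eta}$. In the expansion of $\theta^k$, distinct multisets of primes give distinct frequencies, so \eqref{large} yields $\sum_{|n|\le N}|\theta(n)|^{2k}\le N^{1/2+o(1)}$. By Cauchy--Schwarz,
$$N^{-2\eta}\le E(A)|A'|^{-4}N^{1/2+o(1)},$$
which contradicts Lemma \ref{energy}. Let $A''$ be the set of $a\in A$ with $\theta_i^\sharp(a)\le\beta/2$ for all $i$.

\emph{Intermediate coefficients.} By symmetry we may take $i=1$. Choose a further block $\cG_0$ such that all products $q=p_0p_1\cdots p_k$ with $p_j\in\cG_j$ lie between $\sqrt Ne^{3K}$ and $\sqrt Ne^{O(K)}$. Its scale lies between $e^{K^2/2}$ and $N^{o(1)}$. Apply Lemma \ref{positive} with independent uniform $p_j$. We use the standard function at $p_0$, the function $f^\natural$ at $p_1$, and $f^\flat+f^\natural$ at $p_2,\dots,p_k$. This gives
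\begin{equation}\label{mid}
\sum_{a\in A''}\theta_1^\natural(a)^2\ll\sqrt Ne^{-2K}+\sqrt Ne^{O(K)}\max_{0<|s|\le e^{O(K)}}\E\left|\gamma_{qq'}\Big(\frac s{qq'}\Big)\right|,
\end{equation}
with constants independent of $C$. We claim that the last average is at most $L^{O(1)}R^{-2}+Y^{-1+o(1)}$. For large $C$ this makes \eqref{mid} equal to $o(|A|)$, as required.

Write $q=p_1n$ and $q'=p_1'n'$, where we may assume $p_1\ne p_1'$. As $2|\gamma_n\gamma_{n'}|\le|\gamma_n|^2+|\gamma_{n'}|^2$, it suffices to bound the average of $|\gamma_{p_1p_1'}||\gamma_n|^2$. With $M=p_1p_1'n$, this quantity is $\prod_{p|M}F_p(n'M/p)$. Here $F_p(0)=0$, and for $z\ne0$ we set $F_p(z)=|g_p(s/z)|$ if $p\in\{p_1,p_1'\}$ and $F_p(z)=|g_p(s/z)|^2$ if $p|n$. The coefficients $\widehat F_p(b)=\E_zF_p(z)e(-bz/p)$ have modulus at most $1$.

If $X$ is the largest value of $n'$, the law of $n'$ is bounded by $L^{O(1)}X^{-1}\varphi(n'/X)$. By Poisson summation mod $M$, the average over $n'$ is therefore at most
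$$L^{O(1)}\sum_{|h|\le p_1p_1'}\ \prod_{p|M}\left|\widehat F_p\left(h(M/p)^{-2}\right)\right|.$$
The product for $h=0$ is at most $R^{-2}$, since $\E|g_p|\le1/R$ at $p_1$ and $p_1'$.

For $h\ne0$ we keep only the factors at those of $p_2,\dots,p_{k/2}$ that do not divide $h$. There are at least $k/2-3$ of them. Average over $v=p_{k/2+1}\cdots p_k$ with the other primes fixed. Since $v$ exceeds the product of the primes kept, its law modulo that product is at most $L^{O(1)}$ times the uniform law on the units. For a kept prime $p$ and $c\ne0$, the evaluation of Gauss sums gives
$$\E_z|\widehat F_p(cz^2)|^2\le\frac{\max F_p}p+p^{-1/2}\ll Y^{-\eta}.$$
By the Chinese remainder theorem, the terms with $h\ne0$ contribute at most $Y^{2+o(1)}Y^{-\eta(k/2-3)/2}\le Y^{-1+o(1)}$. This proves the claim.
\end{proof}

\section{The proof of Proposition \ref{key}}\label{transfer}

\subsection{Four families of primes}
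Put $m=\lceil K^2\rceil$, let $J$ be the least integer with $2^J\ge m^3$, and write $n_i=2^{i+1}m$ for $0\le i\le J$. Implied constants in this section are independent of $i$. We shall often use that $J\ll\log L$, so that $J^2$, $J\log L$ are $o(K)$ and $JK=o(m)$.

\emph{Bulk primes.} Put $X=\exp(L^{4/5})$, and let $\nu$ be the law on the primes of $(X,X^2]$ proportional to $1/p$. Then $\nu(p)\le2/p$. With probability $1-o(1)$, $m$ independent such primes are good and distinct. So we may fix $B$ such that, with probability at least $1/L$, they are good, distinct and have product in $(B,2B]$. Bulk primes carry the standard test functions.

\emph{Primes to be frozen.} Take distinct blocks $\cL_1,\dots,\cL_J$ of scales $Z_h=Ze^{O(K)}$. Vaughan's mean value theorem \cite[Chapter 28]{Da} gives
$$\sum_\chi\max_{t\le x}\Big|\sum_{p\le t}\chi(p)\log p\Big|\ll x(\log x)^4,$$
where $\chi$ runs over the primitive characters of conductor at most $x^{1/6}$. By partial summation, the quantities $\max_t|\sum_{p\le t}\nu(p)\chi(p)|$ have sum $L^{O(1)}$ over the primitive $\chi$ of conductor at most $X^{1/6}$. Delete from the $\cL_h$ every $\ell$ for which the conductors divisible by $\ell$ contribute more than $Z^{-1/2}$. This removes only $Z^{1/2}L^{O(1)}$ primes. Suppose now that $D$ is a product of at most $L$ distinct remaining primes, that $(q,D)=1$ and that $qD\le X^{1/6}$. Orthogonality of characters gives, for all $t$ and all units $a$ mod $qD$,
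\begin{equation}\label{equi}
\left|\nu\left(p\le t,\ p\equiv a\ (qD)\right)-\frac{\nu\left(p\le t,\ p\equiv a\ (q)\right)}{|\Z_D^\times|}\right|\le\frac{Z^{-1/3}}{|\Z_{qD}^\times|}.
\end{equation}
The sets $\cL_h$, after this deletion, carry the test functions of Proposition \ref{uniform}.

\emph{Balancing primes.} Choose successively blocks $\cU_J,\dots,\cU_1$ of scales
$$U_h=m^{-2m}e^{O(K)}B\prod_{j>h}U_jZ_j,$$
with standard test functions. We have $U_1>\dots>U_J>X^2$, and $\log(B\prod_hU_hZ_h)\ll2^JmL^{4/5}\ll L^{0.84}$.

\emph{Large primes.} Apply Proposition \ref{flat} with $Y^k=\sqrt Nm^{2m}/(B\prod_hU_hZ_h)$. Let $\mu$ be the law of a product of one uniform prime from each $\cG_j$, and let $G=N^{1/2-o(1)}$ be the product of their scales. Then $\mu$ is supported on $I=\Z\cap(G,2^kG]$, it satisfies $\mu(P)\le L^{O(1)}/G$, and $|\gamma_P|\le e^{O(K)}$ for $P$ in its support.

All these sets of primes are disjoint. A \emph{tuple of level $i$} consists of $n_i$ bulk primes, arranged in $2^{i+1}$ groups of $m$, and of $2^{i+1}$ primes from each $\cL_h$ and each $\cU_h$ with $h>i$. In a random tuple the entries are independent, with law $\nu$ in the bulk and uniform otherwise. For $i<J$ we write such a tuple as $y=(d,u,z)$, where $d$ and $u$ are its entries in $\cL_{i+1}$ and $\cU_{i+1}$. A tuple of level $i+1$ is then a pair $(z,z')$. In arithmetic expressions, a tuple stands for the product of its entries. A tuple is \emph{admissible} if each of its bulk groups has product in $(B,2B]$.

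For $P,Q\in I$ and admissible $(d,u,z)$ of level $i$, the choice of $U_{i+1}$ gives
\begin{equation}\label{ratio}
\frac{Qz}{Pu}=m^{2n_i}e^{O(2^iK)}.
\end{equation}
Let $S_0$ be the maximum of $PQy/N$ over $P,Q\in I$ and admissible $y$ of level $0$. Let $S_{i+1}$ be $2S_i$ times the maximum of \eqref{ratio}. Then
\begin{equation}\label{Si}
S_i=m^{2n_i}e^{O(2^iK)}\le\exp(m^5).
\end{equation}
In particular, every prime in our four families exceeds every $S_i$.

\subsection{The doubling argument}
We shall choose tuples $d_h\in\cL_h^{2^h}$ with distinct entries. Put $D_i=d_1\cdots d_i$. We define functions $\Psi_i(s,P,Q,y)$, for $y$ of level $i$, which by definition vanish unless
\begin{equation}\label{support}
P,Q\in I,\qquad0<|s|\le S_i,\qquad(s,PQ)=1,\qquad y\text{ is admissible}.
\end{equation}
Subject to these conditions, let
$$\Psi_0(s,P,Q,y)=\Big(\frac{NS_0}{PQy}\Big)^{1/2}\widehat\varphi\Big(\frac{sN}{PQy}\Big).$$
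Given $\Psi_i$ and $d_{i+1}$, put
$$\Psi_i^*(s,P,Q,u,z)=\gamma_{d_{i+1}}\Big(\frac s{PQuzD_{i+1}}\Big)\Psi_i\big(s,P,Q,(d_{i+1},u,z)\big).$$
Subject to \eqref{support} at level $i+1$, let
\begin{equation}\label{rec}
\Psi_{i+1}\big(t,Q,Q',(z,z')\big)=\E_u^*\,u\sum_{s,s'}\Psi_i^*(s,P,Q,u,z)\Psi_i^*(s',P,Q',u,z'),
\end{equation}
where $P=(sQ'z'+s'Qz)/(tu)$, and where $\E_u^*$ means that tuples $u$ with a repeated entry contribute zero. By induction, changing the sign of the first argument conjugates $\Psi_i$. The sums we study are
$$\Sigma_i=\E_{P,Q\sim\mu}\,\E_y\sum_s\gamma_{PQy}(x)\Psi_i(s,P,Q,y),\qquad x=\frac s{PQyD_i}.$$

The factor $\gamma_{PQy}(x)$ is symmetric in the bulk primes. The next proposition says that $\Psi_i$ is far from symmetric. We write $\Sym$ for the average over all permutations of the bulk entries.

\begin{prop}\label{sym}
Let $0\le i\le J$ and $n=n_i$. Fix $d_1,\dots,d_i$, the integer $s$, and the entries of $y$ outside the bulk. Let $y^\circ$ consist of the bulk entries of $y$ and any subset of the others. Then
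$$\E_{P,Q\in I}\,\E_{\rm bulk}\,|\gamma_{y^\circ}(x)|^2\,|\Sym\Psi_i(s,P,Q,y)|^2\le e^{O(n)}\frac{m^n}{n!}.$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{key}, assuming Proposition \ref{sym}]
Let $q$ be the product of an integer with law $\mu$, one prime from each $\cL_h$ and $\cU_h$, and $m$ bulk primes conditioned to be distinct with product in $(B,2B]$. By Propositions \ref{uniform} and \ref{flat}, $\E f_q(a)\ge e^{-O(m)}$ for all but $o(|A|)$ elements $a\in A$. Also $q=\sqrt Nm^{2m}e^{O(K)}$, and $q$ takes each value $v$ with probability at most $m!\,e^{O(m)}/v$. The first term in Lemma \ref{positive} is therefore negligible, and we obtain $\sqrt Ne^{-O(m)}\le L^2\sqrt{N/S_0}\,|\Sigma_0|$. That is,
\begin{equation}\label{start}
|\Sigma_0|\ge m^{n_0}e^{-O(n_0)}.
\end{equation}

We claim that for $i<J$ we can choose $d_{i+1}$ so that, with $n=n_i$ and a constant $C$,
\begin{equation}\label{step}
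|\Sigma_i|^2\le L^C\left(|\Sigma_{i+1}|+e^{O(n)}m^n\right).
\end{equation}
Write $y=(d,u,z)$, and let $d_{i+1}$ be a value of $d$ for which the conditional average has modulus at least $|\Sigma_i|$. A repeated entry of $y$ makes $\gamma_y(x)$ vanish, so we may suppose that $d_{i+1}$ and $u$ have distinct entries. Put $R=Pu$ and $H=Qz$, so that $x=s/(RHD_{i+1})$. If $\gamma_H(x)\ne0$ then $(H,R)=1$. For every $P\in I$ and $b\in\Z_R$ define
$$V(P,u,b)=\E_{Q\sim\mu}\E_z\sum_{s\equiv bH\ (R)}\gamma_H(x)\Psi_i^*(s,P,Q,u,z).$$
For $P$ in the support of $\mu$, the remaining factor $\gamma_R(x)$ equals $\gamma_R(b/(RD_{i+1}))$, and its squared modulus has sum at most $R$ over $b$. By Cauchy--Schwarz and the bound $P\mu(P)\le L^C$,
\begin{equation}\label{cs}
|\Sigma_i|^2\le L^C\sum_{P\in I}\E_u^*\,u\sum_{b\in\Z_R}|V(P,u,b)|^2.
\end{equation}
Expand the square, marking the second copy of each variable with a prime, and remove the conjugation by changing the sign of $s'$. The congruence becomes
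$$sH'+s'H=tR,\qquad|t|\le S_{i+1},$$
and we have $x+x'=t/(HH'D_{i+1})$.

Suppose $t\ne0$. We check that $\gamma_H(x)\gamma_{H'}(x')=\gamma_{HH'}(x+x')$. If $(H,H')=1$, a prime $p|H$ does not divide $sH'$, and so it does not divide $R$. Then $x'$ is $p$-integral and $\gamma_p(x)=\gamma_p(x+x')$. The primes of $H'$ are treated in the same way. If instead a prime divides both $H$ and $H'$, then it divides $R$, because it exceeds $|t|$, and both sides vanish. Comparing with \eqref{rec}, we see that the terms with $t\ne0$ contribute exactly $L^C\Sigma_{i+1}$ to \eqref{cs}.

If $t=0$, then $H=H'$ and $s'=-s$, since the prime factors of $HH'$ exceed $S_i$. Let $\varpi(H)$ be the probability that $Qz=H$. The integer $H$ determines $Q$, and it determines $z$ up to order, so $\varpi(H)\le n!\,e^{O(n)}/H$. Apart from the factor $L^C$, these terms contribute
$$\sum_{P\in I}\E_u^*\,u\sum_s\sum_H\varpi(H)^2\,|\gamma_H(x)|^2\,\big|\E(\Psi_i^*\mid Qz=H)\big|^2.$$
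The conditional average is unchanged if $\Psi_i^*$ is replaced by $\Sym\Psi_i^*$. By \eqref{ratio}, $|I|u\varpi(H)\le n!\,e^{O(n)}m^{-2n}$ for every $H$ that contributes. Now use Jensen's inequality, the bounds for $\mu$ and $\gamma_Q$, and Proposition \ref{sym} with $y^\circ=(d_{i+1},z)$. The contribution is at most
$$n!\,m^{-2n}\cdot S_i\cdot e^{O(n)}m^n/n!\le e^{O(n)}m^n.$$
This proves \eqref{step}.

By \eqref{start} there is a constant $C'$ such that $|\Sigma_i|\ge2L^C(m/C')^{n_i}$ for $i=0$. Since $m$ is large and $n_{i+1}=2n_i$, the inequality \eqref{step} carries this bound to every $i\le J$. On the other hand, we may replace $\Psi_J$ by $\Sym\Psi_J$ in $\Sigma_J$. With $n=n_J\ge m^4$, Proposition \ref{sym} and Cauchy--Schwarz give
$$|\Sigma_J|\le e^{O(n)}S_J\,(m^n/n!)^{1/2}\le e^{O(n)}m^{n/2}.$$
The two bounds are incompatible, so $A$ must have a rich quadratic.
\end{proof}

\subsection{Proof of Proposition \ref{sym}}
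We unfold \eqref{rec} along the complete binary tree whose root has height $i$ and whose leaves have height $0$. A \emph{history} $\fh$ assigns to each vertex $v$ of height $h$ an integer $s_v$ with $0<|s_v|\le S_h$, equal to $s$ at the root. If $h\ge1$, it also assigns a tuple $u_v\in\cU_h^{2^h}$ with distinct entries.

A history determines data $(P_v,Q_v,y_v)$ at every vertex, starting from $(P,Q,y)$ at the root. If $v$ has height $h$, children $v',v''$, and $y_v=(z',z'')$, we put
\begin{equation}\label{children}
\begin{gathered}
P_{v'}=P_{v''}=\frac{s_{v'}Q_vz''+s_{v''}P_vz'}{s_vu_v},\qquad Q_{v'}=P_v,\qquad Q_{v''}=Q_v,\\
y_{v'}=(d_h,u_v,z'),\qquad y_{v''}=(d_h,u_v,z'').
\end{gathered}
\end{equation}
Thus $P_v$ and $Q_v$ are linear forms in $P,Q$, whose coefficients are polynomials of degree at most $J$ in each bulk variable. Each leaf receives $2m$ bulk variables, and they enter these forms only through their product. The numbers $x_v=s_v/(P_vQ_vy_vD_h)$ satisfy
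\begin{equation}\label{sumratio}
x_{v'}+x_{v''}=x_v,\qquad\frac{x_{v'}}{x_{v''}}=\frac{s_{v'}Q_vz''}{s_{v''}P_vz'}.
\end{equation}
We can now write $\Psi_i=\sum_\fh w_\fh T_\fh C_\fh\Phi_\fh$, with the following factors.
\begin{itemize}
\item $w_\fh$ is the product of $r/|\cU_h|$ over all entries $r\in\cU_h$ of all the $u_v$. It is at most $(4L)^{i2^i}\le e^{O(n)}$.
\item $T_\fh\ge0$ is the product of the formula for $\Psi_0$ at each leaf and the indicator that $y$ is admissible and all $P_v,Q_v$ lie in $(G,2^kG]$.
\item $C_\fh$ is the indicator that all $P_v,Q_v$ are integers with $(s_v,P_vQ_v)=1$.
\item $\Phi_\fh=\prod_{\ell|D_i}\Phi_{\fh,\ell}$. For an entry $\ell$ of $d_h$, the factor $\Phi_{\fh,\ell}$ is the product of $\gamma_\ell(x_v)$ over the vertices of height $h-1$.
\end{itemize}
As a function of real variables, $T_\fh$ is a product of $O(2^i)$ factors. Each is a function with supremum and variation $e^{O(J)}$, evaluated at a polynomial of degree $O(J)$ in each variable. So $T_\fh$ has supremum $e^{O(n)}$ and total variation $e^{O(n)}$ in each variable separately.

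We first show that few histories contribute at any given point.

\begin{lema}\label{count}
For all $P,Q,y$ we have $\sum_\fh w_\fh T_\fh C_\fh\le e^{O(n)}$.
\end{lema}

\begin{proof}
We count the histories with $T_\fh C_\fh\ne0$, starting at the root. Suppose $s_v,P_v,Q_v,y_v$ are known at a vertex of height $h\ge1$. With $H=P_vz'$, $H'=Q_vz''$ and $R=P_{v'}u_v$, we need $s_{v'}H'+s_{v''}H=s_vR$. If $(a,a',R)$ and $(a_1,a_1',R_1)$ are two possible values of $(s_{v'},s_{v''},R)$, then
$$s_v(a_1R-aR_1)=(a_1a'-aa_1')H.$$
Since $(s_v,H)=1$, it follows that $H$ divides $a_1R-aR_1$. The fractions $a/R$ are in lowest terms, so different solutions give fractions at least $H/(RR_1)$ apart. By \eqref{ratio} and \eqref{Si} there are at most $e^{O(2^hK)}$ solutions. Each $R$ has $O(L)$ prime factors, so it allows at most $e^{O(2^hK)}$ tuples $u_v$. Multiplying over the vertices gives $e^{O(i2^iK)}\le e^{O(n)}$ histories.
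\end{proof}

Write $D=D_i$. The factor $\Phi_{\fh,\ell}$ depends only on the residues mod $\ell$ of $P$, $Q$ and the bulk variables. Here we give it the value zero if some $P_v$ or $Q_v$ of height at least $h-1$ vanishes mod $\ell$. This agrees with its definition, because every such form reappears at height $h-1$. For a function $F$ of the residues mod $D$, let $\langle F\rangle$ be its mean when $P,Q$ are uniform in $\Z_D$ and the bulk variables are uniform in $\Z_D^\times$. For a permutation $\pi$ of the bulk variables, let $F^\pi$ be the permuted function.

\begin{lema}\label{orth}
For all histories $\fh,\fh'$ we have $\langle|\Phi_\fh|^2\rangle\le e^{O(n)}$. If $\pi$ does not preserve the partition of the bulk variables into leaves, then $|\langle\Phi_\fh\overline{\Phi^\pi_{\fh'}}\rangle|\le e^{O(n)}\delta$.
\end{lema}

\begin{proof}
Residues modulo different primes $\ell$ are independent. Fix an entry $\ell$ of $d_h$, and consider only vertices of height at least $h-1$. When $P_vQ_v$ is a unit mod $\ell$, put $\xi_v=\ell x_v\in\Z_\ell^\times$. At the root, $\xi_v$ takes each value with probability at most $1/(\ell-1)$.

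Now reveal the products of the bulk variables below each vertex, going down the tree. The forms $P_v,Q_v$ and the value $\xi_v$ are known before the product below $v$ is split between its children. At that stage the product $\lambda$ below $v'$ is uniform in $\Z_\ell^\times$. By \eqref{sumratio}, $\xi_{v'}+\xi_{v''}=\xi_v$ and $\xi_{v'}/\xi_{v''}=c\lambda^{-2}$, where $c\ne0$ is known. So each pair $(\xi_{v'},\xi_{v''})$ has conditional probability at most $2/(\ell-1)$.

Consequently, let $\mathcal C$ be a set of vertices meeting exactly once every path from the root to height $h-1$, and let $F_v\ge0$ be functions on $\Z_\ell$. The values $\xi_v$ on $\mathcal C$ determine those above it, so
\begin{equation}\label{cut}
\Big\langle\prod_{v\in\mathcal C}F_v(\xi_v)\Big\rangle\le\prod_{v\in\mathcal C}3\,\E F_v,
\end{equation}
where the product on the left is zero if some $\xi_v$ is undefined. Taking all the vertices of height $h-1$ and $F_v=|g_\ell|^2$ gives $\langle|\Phi_{\fh,\ell}|^2\rangle\le3^{2^{i-h+1}}$. The product over all $\ell$ is $3^{i2^{i+1}}\le e^{O(n)}$, which is the first assertion.

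For the second, there are two bulk variables that share a leaf in $\Phi_{\fh'}^\pi$ but lie in different leaves in $\Phi_\fh$. Let $v$ be the lowest common ancestor of the latter two leaves, let $h$ be its height, and let $\ell$ be an entry of $d_h$. Modulo $\ell$ only, multiply one variable by $\lambda\in\Z_\ell^\times$ and the other by $\lambda^{-1}$. This preserves the measure and the function $\Phi^\pi_{\fh'}$. In $\Phi_\fh$ it changes only the factor $g_\ell(\xi_{v'})g_\ell(\xi_{v''})$.

As $\lambda$ varies, the sum $\xi_{v'}+\xi_{v''}=\xi_v$ stays fixed, while the ratio runs twice through a coset of the squares. The ratio $-1$ corresponds to $P_{v'}\equiv0$ and contributes zero. So the average of this factor over $\lambda$ is
$$\frac1{\ell-1}\sum_{b\in\Z_\ell}g_\ell(b)g_\ell(\xi_v-b)\big(1\pm\chi_\ell(b)\chi_\ell(\xi_v-b)\big).$$
Its squared modulus is at most $F_v(\xi_v)$, where
$$F_v=8|g_\ell*g_\ell|^2+8|(\chi_\ell g_\ell)*(\chi_\ell g_\ell)|^2$$
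and convolution is normalised as an average. By Parseval and \eqref{unif}, $\E F_v\ll\delta^2$. Apply \eqref{cut} to $v$ together with the vertices of height $h-1$ that are not its children. It shows that the average of $\Phi_\fh$ over $\lambda$ has mean square at most $e^{O(n)}\delta^2$. Cauchy--Schwarz completes the proof.
\end{proof}

It remains to transfer this orthogonality to the actual variables. Fix $\fh,\fh'$ and $\pi$, and put $T=T_\fh T^\pi_{\fh'}$ and $C=C_\fh C^\pi_{\fh'}$. Let $q$ be the product of all the $|s_v|$ in both histories, and let $\mathfrak r$ be the product of the distinct primes occurring in their tuples $u_v$. Our choices give
$$\log q\ll m^5\ll L^{0.05},\quad\log D\ll L^{0.78},\quad|\Phi_\fh|\le X^{o(1)},\quad\log(\mathfrak ry)\le L^{0.88}.$$
There are $N^{o(1)}$ histories. More precisely,
\begin{equation}\label{mass}
\sum_{\fh,\fh'}\frac{w_\fh w_{\fh'}}{\mathfrak r}\le\exp(O(m^5)).
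\end{equation}
Indeed, there are at most $\exp(O(m^5))$ choices for the $s_v$ and for the pattern of equalities among the $O(J2^J)$ entries of the $u_v$, and the sum of $1/r$ over a block is at most $1$.

\begin{lema}\label{indep}
Let $F$ be a function of the residues mod $D$ with $|F|\le X^{o(1)}$. Then, averaging over $P,Q\in I$ and the bulk primes,
$$\E(TCF)=\E(TC)\langle F\rangle+O\left(e^{O(n)}Z^{-1/3}\,\frac{1+\langle|F|\rangle}{\mathfrak r}\right).$$
\end{lema}

\begin{proof}
The denominators in \eqref{children} involve only primes dividing $q\mathfrak r$, so $C$ is a product of conditions at these primes. The conditions at the primes dividing $q$ depend only on the residues of the variables mod $q$.

Let $r|\mathfrak r$, with $r\in\cU_h$. The condition at $r$ says that the numerator in \eqref{children} vanishes mod $r$ at every vertex $v$, in either history, with $r|u_v$. Such vertices have height $h$. Above that height, each substitution in \eqref{children} is invertible mod $r$. Hence each numerator is a nonzero linear form in $P,Q$ mod $r$, and the condition has density $r^{-1}$ or $r^{-2}$ in $\Z_r^2$, according to the rank of these forms.

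Their $2\times2$ minors are polynomials over $\Z_r$ of degree $O(Jn)$ in the bulk variables. If all the minors vanish identically, the rank is always $1$. Otherwise it is $2$ except with probability $O(Jn/X)$, by the Schwartz--Zippel argument. Here we use that a bulk prime, being smaller than $r$, takes each residue with probability at most $2/X$. So, outside a set of bulk values of probability at most $X^{-1+o(1)}$, the conditions mod $\mathfrak r$ have a constant density $\rho\le1/\mathfrak r$. Their density is at most $1/\mathfrak r$ in all cases.

Now average over $P,Q\in I$. The function $CF$ has period $q\mathfrak rD=N^{o(1)}$, the variation of $T$ is $e^{O(n)}$, and $|I|=N^{1/2-o(1)}$. By partial summation and the Chinese remainder theorem, the average factors over the moduli $q$, $\mathfrak r$, $D$ and the real variables, with an error $N^{-1/2+o(1)}$. Thus
\begin{equation}\label{factor}
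\E(TCF)=\rho\,\E_{\rm bulk}(T_1C_1F_1)+O(X^{-1/2}/\mathfrak r),
\end{equation}
where $T_1$, $C_1$ and $F_1$ are the averages over $P,Q$ of $T$, of the condition mod $q$, and of $F$.

Finally, replace the residues mod $D$ of the bulk primes, one at a time, by independent uniform units. By \eqref{equi} and partial summation, each replacement changes $\E(T_1C_1F_1)$ by at most $e^{O(n)}Z^{-1/3}\langle|F|\rangle$. In this bound we use that, again by \eqref{equi}, the residue mod $D$ of each other bulk prime has law at most twice the uniform law. At the end we obtain $\E(T_1C_1)\langle F\rangle$. Comparing \eqref{factor} with its special case $F=1$ proves the lemma.
\end{proof}

We can now prove Proposition \ref{sym}. For fixed $y$, the weight $|\gamma_{y^\circ}(x)|^2$ depends only on $P,Q$ modulo the entries of $y^\circ$, and it has mean at most $1$ over these residues. These entries are coprime to $q\mathfrak rD$ for every pair of histories. Expand $|\Sym\Psi_i|^2$ and factor the average over $P,Q$ as in the last proof. The mean of the weight is a common factor of all the terms, and so
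$$\E_{P,Q\in I}|\gamma_{y^\circ}(x)|^2|\Sym\Psi_i|^2\le\E_{P,Q\in I}|\Sym\Psi_i|^2+N^{-1/3}.$$
It is therefore enough to bound $\E|\Sym\Psi_i|^2=\E_\pi\E(\Psi_i\overline{\Psi_i^\pi})$.

Apply Lemma \ref{indep} with $F=\Phi_\fh\overline{\Phi^\pi_{\fh'}}$, which has $\langle|F|\rangle\le e^{O(n)}$ by Lemma \ref{orth}. Sum over $\fh,\fh'$, using Lemma \ref{count} for the main terms and \eqref{mass} for the errors. This gives
$$\left|\E(\Psi_i\overline{\Psi_i^\pi})\right|\le e^{O(n)}\max_{\fh,\fh'}\left|\langle\Phi_\fh\overline{\Phi^\pi_{\fh'}}\rangle\right|+\delta.$$
The partition into leaves is preserved by $(2^i)!\,((2m)!)^{2^i}\le e^{O(n)}m^n$ permutations. By Lemma \ref{orth},
$$\E|\Sym\Psi_i|^2\le e^{O(n)}\left(\frac{m^n}{n!}+\delta\right).$$
Since $n!\le\exp(m^5)\le1/\delta$, this proves Proposition \ref{sym}, and with it all the results of the introduction. \qed

\end{document}
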